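\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\lmax}{\ell_{\max}}
\newcommand{\co}{\colon}
\DeclareMathOperator{\ind}{ind}

\title[Lifting polygons along a generating family]{Lifting pseudo-holomorphic polygons along the fibres of a generating family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Lambda$ be a closed Legendrian submanifold of a one-jet space of any dimension, and let $F$ be a generating family for $\Lambda$ that is linear or quadratic at infinity. We show that $F$ induces an augmentation of the Chekanov--Eliashberg algebra over $\Z_2$ whose linearised Legendrian contact homology is the generating family homology of $F$. This was known for Legendrian curves and conjectured in general. We also prove the conjectured bilinearised version, and our isomorphism holds at the level of action-filtered chain complexes. The proof lifts the polygons with boundary on the projection of $\Lambda$ to the cotangent bundle of the domain of the family.
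\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

There are two classical ways of turning the Reeb chords on a closed Legendrian submanifold $\Lambda\subset J^1M=T^*M\times\R$ into a finite-dimensional chain complex.

The first comes from Legendrian contact homology \cite{Che,EGH}, constructed for one-jet spaces by Ekholm, Etnyre and Sullivan \cite{EES}. The chords freely generate a differential graded algebra, the Chekanov--Eliashberg algebra, whose differential counts pseudo-holomorphic polygons in $T^*M$. An augmentation $\epsilon$ of this algebra determines a differential on the vector space spanned by the chords. Its homology $LCH^\epsilon_\bullet(\Lambda)$ is the \emph{linearised Legendrian contact homology}. Bourgeois and Chantraine \cite{BC} defined a bilinearised version $LCH^{\epsilon,\epsilon'}_\bullet(\Lambda)$, which uses two augmentations.

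The second uses only Morse theory, and goes back to Traynor \cite{Tra}, Jordan and Traynor \cite{JT}, and Fuchs and Rutherford \cite{FR}. Suppose that $F(x,\xi)$ and $G(x,\xi')$ are generating families for $\Lambda$. The Reeb chords are then in bijection with the critical points of positive value of the \emph{difference function}
\[\delta(x,\xi,\xi')=F(x,\xi)-G(x,\xi').\]
These critical points span a Morse complex, whose homology is the \emph{generating family homology} $GH_\bullet(F,G)$. One writes $GH_\bullet(F)$ when $F=G$.

The two complexes have the same generators, with the same degrees and the same actions. For Legendrian knots in $J^1\R$, Fuchs and Rutherford \cite{FR} proved that for each generating family $F$ that is linear at infinity there is an augmentation $\epsilon_F$ with
\begin{equation}\label{eq:conj}
GH_\bullet(F)\cong LCH^{\epsilon_F}_\bullet(\Lambda)
\end{equation}
over $\Z_2$. It is conjectured that this holds in every dimension, and that $GH_\bullet(F,G)$ likewise corresponds to bilinearised Legendrian contact homology; both conjectures are stated in \cite[Section 4.2]{BC}. For Legendrian surfaces, Rutherford and Sullivan \cite{RS} showed that a generating family forces the existence of an augmentation. The arguments of \cite{FR} and \cite{RS} depend on combinatorial descriptions of the differential, and no such description is available for general fronts of higher dimension.

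The goal of this paper is to prove both conjectures. One step of our proof is a simple analogue of the lifting of Dimitroglou Rizell \cite{DR}. He lifts the polygons in an exact symplectic manifold $P$ to the symplectisation of $P\times\R$, deduces the regularity of a lift from that of its projection, and uses the extra directions to compare Legendrian contact homology with the Morse theory of an embedded Lagrangian filling. Here the extra directions will be the fibre variables of $F$ and their momenta, and the graph of $dF$ will play the part of the filling. No polygon needs to be described explicitly, and the singularities of the front play no role.

\section{Results}

Throughout the paper, $M$ is a closed connected manifold of dimension $n\ge1$, the closed Legendrian submanifold $\Lambda\subset J^1M$ is generic and possibly disconnected, and coefficients are in $\Z_2$. For $M=\R^n$, see Remark \ref{rem:Rn}. We consider \emph{tame} generating families. These are linear or quadratic at infinity, and may be defined on non-trivial bundles. The precise definitions are in Section \ref{sec:def}.

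\subsection{The augmentation induced by a generating family}

Let $\ell(c)$ be the length of a Reeb chord $c$, and let $x_c$ be the corresponding critical point of $\delta$. We write $(C_\bullet(\Lambda),\partial_{\epsilon,\epsilon'})$ for the bilinearised complex (Section \ref{sec:bilin}), and $(CM_\bullet(F,G),\partial_\delta)$ for the Morse complex spanned by the points $x_c$ (Section \ref{sec:morse}).

\begin{theorem}\label{thm:main}
To every tame generating family $F$ for $\Lambda$ one can assign an augmentation $\epsilon_F$ of the Chekanov--Eliashberg algebra of $\Lambda$, graded with respect to the Maslov potential of $F$, so that the following holds. For any two tame generating families $F$ and $G$ for $\Lambda$ there is an isomorphism of graded complexes
\[\Theta\co(C_\bullet(\Lambda),\partial_{\epsilon_F,\epsilon_G})\to(CM_\bullet(F,G),\partial_\delta)\]
of the form
\[\Theta(c)=x_c+\sum_{\ell(c')<\ell(c)}n_{c'c}\,x_{c'},\qquad n_{c'c}\in\Z_2.\]
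\end{theorem}

The proof is given in Section \ref{sec:proof}, with transversality and compactness postponed to Section \ref{sec:trans}.

\begin{remark}
For knots, Shende \cite{She} used the correspondence between augmentations and sheaves \cite{NRSSZ} to show that, conversely, every linearised homology is a generating family homology. We make no converse claim. In higher dimensions there are equivalences between sheaf categories and partially wrapped Floer-theoretic categories, due to Ganatra, Pardon and Shende \cite{GPS} and to Liu \cite{Liu}. These are Morita equivalences, and do not as stated attach an augmentation of $\Lambda$ to a given sheaf. A direct approach to \eqref{eq:conj}, through gradient staircases of $\delta$, was suggested by Henry and Rutherford \cite{HR}. We use neither sheaves nor staircases.
\end{remark}

\begin{remark}
Besides using a simple analogue of the lifting of \cite{DR}, the proof borrows three ideas. The inductive construction of $\epsilon_F$ is a version of Fukaya's construction of a bounding cochain from a cyclic element \cite[Proposition 6.6]{Fuk}. It was applied to compositions of Lagrangian correspondences in \cite{Fuk} and by Gao \cite{Gao}, in the setting of virtual techniques. Triangles with a free Morse--Bott corner, whose leading term is a constant map, were used by Lekili and Lipyanskiy \cite{LL}. The passage from strips to gradient flow lines is due to Floer \cite{Flo}. What is new here is the comparison of the two complexes in Theorem \ref{thm:main}, for the Chekanov--Eliashberg algebra as defined in \cite{EES}. All of our moduli spaces are transversely cut out.
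\end{remark}

\subsection{Applications}

Passing to homology gives the two conjectures.

\begin{corollary}\label{cor:conj}
In every dimension, tame generating families $F$ and $G$ for $\Lambda$ satisfy
\[GH_\bullet(F)\cong LCH_\bullet^{\epsilon_F}(\Lambda),\qquad GH_\bullet(F,G)\cong LCH_\bullet^{\epsilon_F,\epsilon_G}(\Lambda).\]
In particular, a Legendrian submanifold with no graded augmentation has no tame generating family.
\end{corollary}

Both $\Theta$ and $\Theta^{-1}$ preserve the action filtration. Hence the barcodes of the two theories agree as well.

\begin{corollary}
Let $0<a<b$ be regular values of $\delta=F-G$, and let $N_G$ be the fibre dimension of $G$. The subquotient of $(C_\bullet(\Lambda),\partial_{\epsilon_F,\epsilon_G})$ spanned by the chords with $a<\ell(c)<b$ has homology
\[H_{\bullet+N_G+1}(\{\delta\le b\},\{\delta\le a\}).\]
These identifications commute with the maps obtained by increasing $a$ and $b$.
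\end{corollary}

The invariants of \cite{Tra,JT} concern links whose two components have separate generating families. Ng and Traynor \cite{NT} found them to agree with holomorphic invariants for many links in $J^1S^1$. The following general statement is proved in Section \ref{sec:end}.

\begin{corollary}\label{cor:link}
Let $\Lambda=\Lambda_0\sqcup\Lambda_1$, and let $F_0$ and $F_1$ be tame generating families for $\Lambda_0$ and $\Lambda_1$ with the same fibre dimension. There is a graded augmentation of $\Lambda$ that vanishes on all chords between $\Lambda_0$ and $\Lambda_1$ and has the following property. The summand of the linearised complex spanned by the chords from $\Lambda_0$ to $\Lambda_1$ is isomorphic, as a filtered graded complex, to the Morse complex spanned by the critical points of $F_1-F_0$ of positive value, graded as in Section \ref{sec:morse}.
\end{corollary}

\begin{remark}\label{rem:Rn}
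The results also cover closed Legendrian submanifolds of $\R^{2n+1}=J^1\R^n$ with generating families that equal a non-zero linear form of $\xi$ outside a compact set. Identify $\R^n$ with an open cube in a large flat torus, by a diffeomorphism that is the identity on a ball containing the base projection of $\Lambda$. Every such family extends to the torus. Polygons in $T^*T^n$ lift to the universal cover, with boundary on a single translate of the projection of $\Lambda$, so the Chekanov--Eliashberg algebra is unchanged. So is the generating family homology, by the Mayer--Vietoris sequence, since the region of the base over which $\delta$ is linear contributes nothing.
\end{remark}

\section{General definitions}\label{sec:def}

\subsection{Legendrian submanifolds}

A cotangent bundle $T^*Q$ carries the forms $\theta=p\,dq$ and $\omega=-d\theta$, and $J^1Q$ carries the contact form $dz-\theta$. Let $\Pi\co J^1Q\to T^*Q$ be the projection, and put $P=T^*M$.

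A point of a Legendrian submanifold is \emph{graphical} if the submanifold is the one-jet of a function near that point. A Reeb chord $c$ on $\Lambda$ is a pair of points $c^\pm\in\Lambda$ with $\Pi(c^+)=\Pi(c^-)$ and $\ell(c)=z(c^+)-z(c^-)>0$. By saying that $\Lambda$ is \emph{generic} we mean that its front is generic, that the self-intersections of $\Pi(\Lambda)$ are transverse double points, and that all the points $c^\pm$ are graphical. We set $\lmax=2\max_\Lambda|z|$, which bounds the length of every chord.

A \emph{Maslov potential} is a locally constant integer-valued function on the graphical points that increases by one from the lower to the upper sheet at each cusp edge.

\subsection{Generating families}

Let $E\to M$ be a fibre bundle with fibre dimension $N_F$, and let $F\co E\to\R$ be a function whose fibre derivative vanishes transversely along a set $\Sigma_F$. It is a \emph{generating family} for $\Lambda$ if
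\[\Sigma_F\to J^1M,\qquad (x,\xi)\mapsto(x,\partial_xF,F),\]
is a diffeomorphism onto $\Lambda$. A graphical point of $\Lambda$ corresponds to a non-degenerate fibrewise critical point. The Morse index of the latter defines a Maslov potential $\mu_F$.

We call $F$ \emph{tame} if $E$ has finitely many components, each of the following form (compare \cite{RS}). The component is $E'\times\R^k$, where $E'\to M$ has closed fibres and $k\ge0$. Outside a compact subset of it, $F$ is a fixed non-zero linear form, or a fixed non-degenerate quadratic form, on $\R^k$.

\subsection{Almost complex structures}\label{sec:acs}

For each closed manifold $Z$ that appears as a factor below, fix a compatible almost complex structure $J_Z$ on $T^*Z$ that is cylindrical outside a compact set. There it is invariant under dilations of the fibres, and the fibre norm $r_Z$ is plurisubharmonic.

A compatible almost complex structure $J$ on a product $\prod_i T^*Z_i$ is \emph{admissible} if there is an $R$ such that, for each $i$, the projection $\pi_i$ to $T^*Z_i$ is $(J,J_{Z_i})$-holomorphic on $\{r_{Z_i}\ge R\}$. For a family of such structures we require a single $R$. The maximum principle, applied to each $r_{Z_i}$, confines all curves with a given compact boundary condition to a compact set.

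Admissibility is preserved by products and by compactly supported changes. Admissible structures can also be patched together with partitions of unity. Indeed, with $J^0=\bigoplus J_{Z_i}$, the map $J\mapsto S=(J+J^0)^{-1}(J-J^0)$ identifies the compatible structures with a convex set, and $\pi_i$ is holomorphic exactly where the linear condition $d\pi_i\circ S=0$ holds.

\section{Background on Legendrian contact homology}

\subsection{Polygons}

We need slightly more general boundary conditions than those of \cite{EES}. Let $K$ be a disjoint union of closed Legendrian submanifolds of $J^1Q$, which are allowed to meet one another, with a Maslov potential $\mu$. A \emph{corner} is a pair $(k^-,k^+)$ of points of $K$ with $\Pi(k^-)=\Pi(k^+)$. Its \emph{action} is $z(k^+)-z(k^-)$. A component $C$ of the set of corners is \emph{clean} if it is a manifold whose tangent spaces are the intersections of the tangent spaces of the two sheets of $\Pi(K)$. Its action $\ell(C)$ is then constant, and its \emph{degree} is
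\begin{equation}\label{eq:deg}
\deg C=\mu(k^+)-\mu(k^-)+\ind(f^+-f^-).
\end{equation}
Here $(k^-,k^+)\in C$ is any corner at which the sheets are the one-jets of functions $f^\pm$, and $\ind$ is the number of negative eigenvalues of the Hessian. All components used below contain such corners.

A \emph{polygon} is a pseudo-holomorphic map of finite energy from a disc with boundary punctures to $T^*Q$, together with a continuous lift of its boundary to $K$, that converges to a corner at each puncture. One puncture is the \emph{output}; there the lift jumps from $k^-$ to $k^+$ along the boundary orientation. The others are \emph{inputs}; there it jumps from $k^+$ to $k^-$. We prescribe the components containing the corners, but never the position of a corner in its component. The almost complex structure is admissible. It may depend on the point of the domain, in a way that is translation invariant on strip-like ends.

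If the output is in $C_0$ and the inputs are in $C_1,\dots,C_m$, then Stokes' theorem gives
\begin{equation}\label{eq:area}
0\le\int u^*\omega=\ell(C_0)-\sum_{i=1}^m\ell(C_i).
\end{equation}
The area vanishes only for constant maps.

\subsection{Dimension, compactness and gluing}

We use the following standard facts. For transverse double points they are in \cite{EES}, with the grading formula of \cite[Lemma 3.4]{EES0}. For clean corners, see \cite{FOOO,Sch} and, in the immersed case, \cite{IS,Fuk}. The analysis at a puncture or a node only involves two embedded sheets of the boundary condition.

\begin{theorem}\label{thm:standard}
Suppose that all corners with action in $[0,\lmax]$ are clean, and consider polygons whose corners have action in this interval.
\begin{enumerate}
\item A polygon converges exponentially at its punctures. Its linearised operator, on a Sobolev space with small exponential weights extended by the tangent spaces of the $C_i$, is Fredholm of index
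\begin{equation}\label{eq:index}
\deg C_0+\dim C_0-\sum_{i=1}^m\deg C_i.
\end{equation}
Call the polygon \emph{regular} if this operator, extended by the variations of the punctures, is surjective. Near a regular polygon the moduli space is a manifold whose dimension is \eqref{eq:index} plus $m-2$.
\item A sequence of polygons with fixed corner components has a subsequence that converges to a stable tree of polygons. At each node the output of one polygon agrees with an input of another.
\item Consider two moduli spaces of regular polygons, and the evaluation maps to a component $C$ at the output of one and at an input of the other. Suppose that these maps are transverse and that their fibre product has dimension zero. Then each point of the fibre product is the limit of exactly one end of the one-dimensional moduli space of glued polygons.
\end{enumerate}
\end{theorem}

In (2) there are no sphere bubbles, by exactness, and a node with no jump is regarded as a corner $(k,k)$. Corners with action outside $[0,\lmax]$ do not matter. By Stokes' theorem, the action along a thin neck lies, up to a small error, between $0$ and the action of the output.

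A polygon in a moduli space of dimension zero is called \emph{rigid}, and $\#$ denotes the number of rigid elements modulo two.

\subsection{The Chekanov--Eliashberg algebra}

For a chord $c$ and a word $\bb=b_1\cdots b_m$ of chords, let $\M(c;\bb)$ be the moduli space of non-constant $J_P$-holomorphic polygons in $P$ with boundary on $\Lambda$, output $c$, and inputs $b_1,\dots,b_m$ in this order. We fix once and for all an admissible $J_P$ for which all these spaces are regular, which is integrable near the double points, and for which the sheets of $\Pi(\Lambda)$ are real analytic there. Such structures exist by \cite[Proposition 2.3]{EES}.

The Chekanov--Eliashberg algebra $\A$ is the free unital $\Z_2$-algebra on the chords, with the derivation given by
\[\partial c=\sum_\bb\#\M(c;\bb)\,\bb.\]
By \cite[Theorem 1.1]{EES}, $\partial^2=0$, and the stable tame isomorphism type of $(\A,\partial)$ is a Legendrian isotopy invariant that does not depend on $J_P$.

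Given generating families $F$ and $G$, we put
\[|c|_{F,G}=\mu_F(c^+)-\mu_G(c^-)+\ind(f^+-f^-)-1,\qquad |c|_F=|c|_{F,F},\]
where $f^\pm$ are the local defining functions of $\Lambda$ at $c^\pm$. The differential $\partial$ has degree $-1$ for $|\cdot|_F$. If $\Lambda$ is connected, then $|\cdot|_F$ is the usual grading, and $|\cdot|_{F,G}$ differs from it by a constant.

\subsection{Bilinearised Legendrian contact homology}\label{sec:bilin}

An \emph{augmentation} is a unital algebra map $\epsilon\co\A\to\Z_2$ with $\epsilon\circ\partial=0$. It is \emph{graded} if it vanishes on the chords of non-zero degree. Let $C(\Lambda)$ be the vector space spanned by the chords. Two augmentations define a linear map $L\co\A\to C(\Lambda)$ by
\[L(b_1\cdots b_m)=\sum_{i=1}^m\epsilon(b_1\cdots b_{i-1})\,\epsilon'(b_{i+1}\cdots b_m)\,b_i.\]
The bilinearised differential is $\partial_{\epsilon,\epsilon'}c=L(\partial c)$, and the linearised one is the case $\epsilon=\epsilon'$. We have
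\begin{equation}\label{eq:L}
L(yy')=\epsilon'(y')L(y)+\epsilon(y)L(y'),\qquad L\circ\partial=\partial_{\epsilon,\epsilon'}\circ L.
\end{equation}
The second identity holds because both of its sides satisfy the product rule in the first, and they agree on generators.

If $\epsilon$ is graded for $|\cdot|_F$ and $\epsilon'$ for $|\cdot|_G$, then $\partial_{\epsilon,\epsilon'}$ has degree $-1$ for $|\cdot|_{F,G}$, and we grade $C(\Lambda)$ in this way. To check this, note that $\kappa=\mu_F-\mu_G$ is constant on each component of $\Lambda$, that $|b|_F=|b|_G+\kappa(b^+)-\kappa(b^-)$, and that $|b|_{F,G}=|b|_G+\kappa(b^+)$. For a polygon contributing $b_i$ to $\partial_{\epsilon,\epsilon'}c$, the sum $\sum_{j<i}|b_j|_G$ therefore telescopes to $\kappa(b_i^+)-\kappa(c^+)$.

\section{Background on generating family homology}

\subsection{The Morse complex}\label{sec:morse}

Let $F$ and $G$ be tame generating families for $\Lambda$, defined on $E_F$ and $E_G$, and let $\delta=F-G$ on $E_F\times_ME_G$. A critical point of $\delta$ is a pair of points of $\Lambda$ with the same image under $\Pi$. Those of positive value are the points $x_c=(c^+,c^-)$, and $\delta(x_c)=\ell(c)$. By the Morse lemma with parameters, $x_c$ is non-degenerate of index
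\begin{equation}\label{eq:morseindex}
\ind(f^+-f^-)+\mu_F(c^+)+N_G-\mu_G(c^-)=|c|_{F,G}+N_G+1.
\end{equation}

Each component of $E_F\times_ME_G$ is the product of a closed manifold and a Euclidean space. Take a metric that is a product metric outside a compact set, and for which the stable and unstable manifolds of the points $x_c$ meet transversely. By tameness, $|\nabla\delta|$ is bounded away from zero outside a compact set. Hence, for each $a>0$, the part of the unstable manifold of $x_c$ under $-\nabla\delta$ that lies in $\{\delta\ge a\}$ is relatively compact.

We let $CM_\bullet(F,G)$ be spanned by the points $x_c$, placed in degree $|c|_{F,G}$, and we let $\partial_\delta$ count rigid negative gradient flow lines. For small $a>0$ and large $b$, its homology is
\[GH_\bullet(F,G)=H_{\bullet+N_G+1}(\{\delta\le b\},\{\delta\le a\}).\]

\subsection{Closed models}

It is convenient to make the fibre closed and the bundle trivial. A \emph{closed model of height $h>2\lmax$} is a function $F\co M\times V\to\R$, with $V$ closed, that satisfies $|F|\le h$ and generates $\Lambda$ on the open set $\{|F|<h\}$. We write $\Sigma_F$ for the set of fibrewise critical points in this open set. The other fibrewise critical points have value $\pm h$ and may be degenerate.

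Two closed models $F$ and $G$ are \emph{separated} if their heights differ by more than $\lmax$. In that case all critical points of $F-G$ with value in $[-\lmax,\lmax]$ come from $\Sigma_F$ and $\Sigma_G$. The complex $CM_\bullet(F,G)$ spanned by the points $x_c$ is then defined as before. The following elementary lemma is proved in the appendix.

\begin{lemma}\label{lem:model}
Every tame generating family $F$ has a sequence of closed models $F_i$, with $\mu_{F_i}=\mu_F$ and heights tending to infinity, such that the following holds. Let $G_j$ be the sequence belonging to a tame family $G$, and fix a metric defining $CM_\bullet(F,G)$. If $i$ and $j$ are large and $F_i$ and $G_j$ are separated, then $CM_\bullet(F_i,G_j)=CM_\bullet(F,G)$ as complexes, for a metric that is Morse--Smale for the points $x_c$. Moreover, $F_i$ is a disjoint union of functions, one for each component of the domain of $F$, each generating the corresponding part of $\Lambda$.
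\end{lemma}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Until Section \ref{sec:end}, the functions $F\co M\times V\to\R$ and $G\co M\times W\to\R$ are separated closed models. We will define an intermediate differential $d$ on $C(\Lambda)$, and two isomorphisms
\[(C(\Lambda),\partial_{\epsilon_F,\epsilon_G})\xleftarrow{\ \Phi\ }(C(\Lambda),d)\xrightarrow{\ \Psi\ }(CM(F,G),\partial_\delta).\]

\subsection{Lifting polygons}

For $K\subset J^1Q$ and a closed manifold $Z$, let $K\times Z\subset J^1(Q\times Z)$ be the product of $K$ with the zero-section of $T^*Z$. Its corner components are the products $C\times Z$. The next lemma, proved in Section \ref{sec:trans}, is our counterpart of \cite[Theorem 2.1]{DR}. The manifold $Z$ takes the place of the translations of the symplectisation.

\begin{lemma}\label{lem:lift}
Let $J$ be a possibly domain-dependent structure on $T^*Q$. The $(J\oplus J_Z)$-holomorphic polygons with boundary on $K\times Z$ are exactly the pairs $(u,\xi)$, where $u$ is a $J$-holomorphic polygon with boundary on $K$ and $\xi\in Z$ is a constant. The lift $(u,\xi)$ is regular if and only if $u$ is.
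\end{lemma}

In particular, if a corner of $u$ is transverse, then evaluation of the lifts at that corner is a submersion onto $\{\mathrm{point}\}\times Z$, and exactly one lift of $u$ passes through each point.

\subsection{Strips on the graph of $dF$}\label{sec:strips}

In $J^1(M\times V)$ consider
\[A=\Lambda\times V,\qquad B_F=j^1F.\]
Give $A$ the Maslov potential $\mu_F$, and $B_F$ the potential zero. The corners of $A$ of positive action form the clean manifolds $c\times V$, which have degree $|c|_F+1$. We call them \emph{pure}.

Now let $(k^-,k^+)\in A\times B_F$ be a corner with action in $[-\lmax,\lmax]$. Then $k^+$ lies over a fibrewise critical point, which belongs to $\Sigma_F$ because of the bound on the action. Such corners therefore correspond to pairs $(\lambda^-,\lambda^+)$ of points of $\Lambda$ with $\Pi(\lambda^-)=\Pi(\lambda^+)$.

A vector tangent to both sheets has no component along the fibres of $T^*V$, so it is tangent to $\Sigma_F\cong\Lambda$. The intersection of the two tangent spaces is thus identified with $d\Pi(T_{\lambda^-}\Lambda)\cap d\Pi(T_{\lambda^+}\Lambda)$. It follows that all these corners are clean. Those of non-negative action are:
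\begin{itemize}
\item the \emph{diagonal} $\Delta_F=\{\lambda^-=\lambda^+\}\cong\Lambda$, of action $0$ and degree $0$;
\item a transverse corner $\hat c=(c^-,c^+)$ for each chord, of action $\ell(c)$ and degree $|c|_F+1$.
\end{itemize}
The degrees follow from \eqref{eq:deg}, since $\ind(F-f^-)=\mu_F(\lambda^+)+\ind(f^+-f^-)$.

Choose admissible structures $J^F_t$, $t\in[0,1]$, on $P\times T^*V$, with $J_t^F=J_P\oplus J_V$ for $t\le1/2$. Let $e$ be either $\Delta_F$ or a corner $\hat c'$. We define $\N_F(\hat c;e,\bb)$ to be the space of polygons
\[u\co(\R\times[0,1])\setminus\{(s_1,0),\dots,(s_m,0)\}\to P\times T^*V,\qquad \partial_su+J_t^F\partial_tu=0,\]
with $\{t=0\}$ on $A$ and $\{t=1\}$ on $B_F$, with output $\hat c$ at $s=+\infty$, input $e$ at $s=-\infty$, and pure inputs $b_i\times V$ at the points $(s_i,0)$. The numbers $s_1<\dots<s_m$ are free to vary, and we divide by translation. The constant strip from $\hat c$ to itself without pure inputs is excluded. By \eqref{eq:index}, the expected dimension of $\N_F(\hat c;\Delta_F,\bb)$ is $|c|_F-|\bb|_F$.

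\begin{proposition}\label{prop:strips}
For generic $J^F_t$ all these moduli spaces are regular, and those of dimension zero are finite. Moreover:
\begin{enumerate}
\item For each $c$ there is exactly one element of area zero. It is rigid, and it belongs to $\N_F(\hat c;\Delta_F,c)$.
\item The ends of a one-dimensional space $\N_F(\hat c;\Delta_F,\bb)$ correspond bijectively to the pairs of rigid elements in
\begin{align*}
&\N_F(\hat c;\Delta_F,\bb_1c'\bb_3)\times\M(c';\bb_2),&&\bb=\bb_1\bb_2\bb_3,\\
&\N_F(\hat c';\Delta_F,\bb_1)\times\N_F(\hat c;\hat c',\bb_2),&&\bb=\bb_1\bb_2.
\end{align*}
\end{enumerate}
\end{proposition}

This is proved in Section \ref{sec:trans}. Define elements of $\A$ by
\[w^F_c=\sum_\bb\#\N_F(\hat c;\Delta_F,\bb)\,\bb,\qquad D_{c'c}=\sum_\bb\#\N_F(\hat c;\hat c',\bb)\,\bb.\]
The sums are finite by \eqref{eq:area}. Part (1) and \eqref{eq:area} give
\begin{equation}\label{eq:leading}
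w_c^F=c+r_c,
\end{equation}
where $r_c$ is a sum of words, possibly including the empty one, in chords shorter than $c$. Since the number of ends in part (2) is even, we also have
\begin{equation}\label{eq:dw}
\partial w_c^F=\sum_{c'}w^F_{c'}D_{c'c}.
\end{equation}

\subsection{The augmentation}

\begin{lemma}\label{lem:aug}
There is a unique unital algebra map $\epsilon_F\co\A\to\Z_2$ with $\epsilon_F(w^F_c)=0$ for all $c$. It is an augmentation, graded for $|\cdot|_F$.
\end{lemma}

\begin{proof}
By \eqref{eq:leading} the condition reads $\epsilon_F(c)=\epsilon_F(r_c)$. This determines $\epsilon_F$ by induction on length. Every word of $r_c$ has degree $|c|_F$. If $|c|_F\ne0$, then each such word contains a chord of non-zero degree, and so $\epsilon_F(c)=0$ by induction.

By \eqref{eq:dw}, the map $\epsilon_F\circ\partial$ vanishes on each $w_c^F$. Its kernel is a unital subalgebra, by the Leibniz rule. The elements $w^F_c$ generate $\A$, again by \eqref{eq:leading} and induction on length. Hence $\epsilon_F\circ\partial=0$.
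\end{proof}

The same construction in $P\times T^*W$ gives elements $w_c^G$ and an augmentation $\epsilon_G$. Let $L$ be the map of Section \ref{sec:bilin} for the pair $(\epsilon_F,\epsilon_G)$, and define endomorphisms of $C(\Lambda)$ by
\[d(c)=\sum_{c'}\epsilon_G(D_{c'c})\,c',\qquad \Phi(c)=L(w_c^F).\]

\begin{lemma}\label{lem:Phi}
The element $\Phi(c)$ is $c$ plus a sum of shorter chords, and $\partial_{\epsilon_F,\epsilon_G}\circ\Phi=\Phi\circ d$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:leading}. By \eqref{eq:L} and \eqref{eq:dw},
\[\partial_{\epsilon_F,\epsilon_G}\Phi(c)=L(\partial w_c^F)=\sum_{c'}\epsilon_G(D_{c'c})L(w^F_{c'})+\sum_{c'}\epsilon_F(w^F_{c'})L(D_{c'c}).\]
The first sum is $\Phi(d(c))$, and the second vanishes.
\end{proof}

\subsection{Triangles}\label{sec:triangles}

We now lift once more, to $X=P\times T^*V\times T^*W$. The boundary conditions are
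\[\widetilde A=\Lambda\times V\times W,\qquad \widetilde B_F=B_F\times W,\qquad \widetilde B_G=B_G\times V.\]
The last two are the one-jets of $F$ and $G$, regarded as functions on $M\times V\times W$. The corners in $\widetilde B_G\times\widetilde B_F$ are therefore the critical points of $\delta=F-G$.

Since the models are separated, those with action in $[-\lmax,\lmax]$ again correspond to pairs $(\lambda^-,\lambda^+)$ in $\Lambda$ with the same projection. They are clean, because a vector tangent to both sheets projects to vectors tangent to $\Sigma_F$ and $\Sigma_G$ with the same image in $TP$. Those of positive action are the points $x_c$. All other corners with action in $[0,\lmax]$ are products of corners considered before with $V$ or $W$. Thus Theorem \ref{thm:standard} applies in $X$.

Fix a metric defining $CM_\bullet(F,G)$. By Lemma \ref{lem:floer} there are admissible structures $J^\delta_t$ on $X$ with the following property. The strips with $\{t=0\}$ on $\widetilde B_G$, $\{t=1\}$ on $\widetilde B_F$, output $x_c$ and input $x_{c'}$ are regular, and they correspond bijectively to the negative gradient flow lines from $x_c$ to $x_{c'}$.

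Take a disc with three boundary punctures and fix strip-like ends. Starting at the output and following the boundary orientation, label its sides $\widetilde B_F$, $\widetilde B_G$ and $\widetilde A$. Using Section \ref{sec:acs}, choose admissible structures $J$ on $X$, depending on the point of this disc, that are equal to
\begin{itemize}
\item $J_t^F\oplus J_W$ on the end between $\widetilde A$ and $\widetilde B_F$;
\item $J_t^\delta$ on the end between $\widetilde B_F$ and $\widetilde B_G$;
\item $J_t^G\oplus J_V$ on the end between $\widetilde B_G$ and $\widetilde A$;
\item $J_P\oplus J_V\oplus J_W$ near the side $\widetilde A$.
\end{itemize}
Let $e$ be one of the corners $\Delta_G$ or $\hat a$ of $(\Lambda\times W)\cup B_G$, where $a$ is a chord. We define $\T(\hat c;x_{c'},e,\bb)$ to be the space of $J$-holomorphic polygons with these boundary labels, with output $\hat c\times W$, inputs $x_{c'}$ and $e\times V$, and further pure inputs $b_i\times V\times W$ at freely varying points of the side $\widetilde A$.

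\begin{proposition}\label{prop:triangles}
For generic $J$ all these moduli spaces are regular, and those of dimension zero are finite. Moreover:
\begin{enumerate}
\item For each $c$ there is exactly one element of area zero. It is rigid, and it belongs to $\T(\hat c;x_c,\Delta_G,\emptyset)$.
\item The ends of a one-dimensional space $\T(\hat c;x_{c'},\Delta_G,\bb)$ correspond bijectively to the pairs of rigid elements in
\begin{align*}
&\T(\hat c;x_{c'},\Delta_G,\bb_1a\bb_3)\times\M(a;\bb_2),&&\bb=\bb_1\bb_2\bb_3,\\
&\T(\hat a;x_{c'},\Delta_G,\bb_1)\times\N_F(\hat c;\hat a,\bb_2),&&\bb=\bb_1\bb_2,\\
&\{\text{flow lines from $x_a$ to $x_{c'}$}\}\times\T(\hat c;x_a,\Delta_G,\bb),\\
&\N_G(\hat a;\Delta_G,\bb_1)\times\T(\hat c;x_{c'},\hat a,\bb_2),&&\bb=\bb_1\bb_2,
\end{align*}
where $a$ runs over all chords.
\end{enumerate}
\end{proposition}

This is also proved in Section \ref{sec:trans}. Put
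\[T_{c'c}=\sum_\bb\#\T(\hat c;x_{c'},\Delta_G,\bb)\,\bb,\qquad \Psi(c)=\sum_{c'}\epsilon_G(T_{c'c})\,x_{c'}.\]

\begin{lemma}\label{lem:Psi}
The element $\Psi(c)$ is $x_c$ plus a sum of critical points of lower value, and $\partial_\delta\circ\Psi=\Psi\circ d$.
\end{lemma}

\begin{proof}
The first claim follows from part (1) and \eqref{eq:area}. Write $\partial_\delta x_a=\sum m_{c'a}x_{c'}$ and $H_{c'ac}=\sum_\bb\#\T(\hat c;x_{c'},\hat a,\bb)\,\bb$. Part (2) gives the identity
\[\partial T_{c'c}+\sum_aT_{c'a}D_{ac}+\sum_am_{c'a}T_{ac}+\sum_aw_a^GH_{c'ac}=0\]
in $\A$. Apply $\epsilon_G$. The first and the last term vanish by Lemma \ref{lem:aug}. The other two are the coefficients of $x_{c'}$ in $\Psi(d(c))$ and in $\partial_\delta\Psi(c)$.
\end{proof}

\subsection{Conclusion}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $F$ be a tame family, with closed models $F_i$ as in Lemma \ref{lem:model}. Choose generic structures $J^{F_i}_t$, and let $\epsilon_{F_i}$ be the resulting augmentations. Since $\A$ has only finitely many augmentations, we may pass to a subsequence on which $\epsilon_{F_i}$ is constant. We define $\epsilon_F$ to be this augmentation. No second family is involved in its definition.

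Now let $F$ and $G$ be two tame families, possibly equal. Take $i$ large, and then $j$ so large that $F_i$ and $G_j$ are separated. Lemmas \ref{lem:Phi} and \ref{lem:Psi} show that $\Psi\circ\Phi^{-1}$ is a chain map
\[(C(\Lambda),\partial_{\epsilon_F,\epsilon_G})\to CM(F_i,G_j)=CM(F,G)\]
that sends $c$ to $x_c$ plus terms of lower action. Both differentials have degree $-1$, so the degree-preserving part $\Theta$ of this map is again a chain map. It has the same leading terms, and is therefore an isomorphism.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:link}]
Apply the theorem with $F=G$ equal to the disjoint union of the two given families. Call a chord \emph{mixed} if it has one end on $\Lambda_0$ and the other on $\Lambda_1$.

Let $c$ be a mixed chord with $c^+\in\Lambda_k$. A strip is connected, and the closed models of $F$ are disjoint unions. So the diagonal input of a strip counted by $w_c^F$ lies on $\Lambda_k$. Its boundary on $A$ runs from there to $c^-\notin\Lambda_k$, and thus every word of $r_c$ contains a mixed chord. By induction on length, $\epsilon_F$ vanishes on all mixed chords.

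Both complexes now split into four summands, according to which $\Lambda_k$ contains each end of a chord. The part of $\Theta$ that preserves the summands is a chain map with the same leading terms. It gives the required isomorphism.
\end{proof}

\section{Transversality and compactness}\label{sec:trans}

\subsection{Lifted polygons and constant polygons}

As in \cite[Section 8]{DR}, we establish regularity by computing a kernel and comparing its dimension with the index.

\begin{proof}[Proof of Lemma \ref{lem:lift}]
The $T^*Z$-component of a polygon is $J_Z$-holomorphic and has boundary on the zero-section, where $\theta$ vanishes. Its area is zero, so it is a constant $\xi\in Z$. Conversely, every pair $(u,\xi)$ is a polygon.

The linearised operator at $(u,\xi)$ splits as $D_u\oplus D_\xi$. Variations of the punctures only affect the first summand, because $\xi$ is constant. The operator $D_\xi$ is the standard Cauchy--Riemann operator on $T_\xi Z\otimes\C$, with real boundary values and free limits at the punctures. By the same area argument, its kernel consists of the real constants. By \eqref{eq:index}, its index is $\dim Z$. Hence $D_\xi$ is surjective.
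\end{proof}

\begin{lemma}\label{lem:const}
The strips and triangles of area zero are those listed in Propositions \ref{prop:strips}(1) and \ref{prop:triangles}(1). They are regular and rigid for every choice of almost complex structures.
\end{lemma}

\begin{proof}
Such a polygon is constant, and its boundary lift is constant between consecutive punctures. It lies over a double point of $\Pi(\Lambda)$, whose only preimages are $c^+$ and $c^-$.

For a strip with output $\hat c$, the side $B_F$ is at $c^+$, and the side $A$ ends at $c^-$. Each pure input jumps from $c^+$ to $c^-$, so there is at most one. If there is none, we have the excluded constant strip. If there is one, then the side $A$ starts at $c^+$, and the input at $s=-\infty$ lies in $\Delta_F$. This gives exactly one element of $\N_F(\hat c;\Delta_F,c)$.

For a triangle, the side $\widetilde B_F$ is at $c^+$. So the first input is $x_c$, and the side $\widetilde B_G$ is at $c^-$. No further downward jump is possible. Hence the second input lies in $\Delta_G\times V$, and there are no pure inputs. The triangle is the constant map to $x_c$.

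Both domains have three punctures, and so have no moduli. For the strip, the index \eqref{eq:index} is
\[(|c|_F+1)-0-(|c|_F+1)=0.\]
For the triangle, give $\widetilde A$ the potential $\mu_G$. Then $\hat c\times W$ has degree $|c|_{F,G}+1$, and $\Delta_G\times V$ has degree zero. By \eqref{eq:morseindex} the index is
\[(|c|_{F,G}+1+\dim W)-(|c|_{F,G}+\dim W+1)-0=0.\]

An element $\zeta$ of the kernel takes values in a fixed symplectic vector space. It is holomorphic for a family of compatible linear complex structures, has boundary on three Lagrangian subspaces, and converges exponentially at the punctures. Its energy is $\frac12\int_\partial\omega(\zeta,d\zeta)=0$. So $\zeta$ is a constant lying in all three subspaces. Two of these are transverse, namely those meeting at $\hat c$ for the strip, and those meeting at $x_c$ for the triangle. Thus the kernel vanishes, and so does the cokernel.
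\end{proof}

\subsection{Non-constant strips and triangles}

\begin{lemma}\label{lem:generic}
For generic $J_t^F$, all non-constant strips are regular. With $J^F_t$, $J^G_t$ and $J^\delta_t$ fixed, all non-constant triangles are regular for generic $J$.
\end{lemma}

\begin{proof}
We perturb $J^F_t$ for $1/2<t<1$, inside a fixed compact neighbourhood of the boundary conditions. By the usual Sard--Smale argument \cite{FHS}, it suffices to find, for each non-constant strip $u$, a non-empty open set of points $(s,t)$ with the following properties: $1/2<t<1$; the point $u(s,t)$ lies in this neighbourhood; $\partial_su(s,t)\neq0$; and $u(s,t)$ differs from the two limits of $u$ and from all $u(s',t)$ with $s'\ne s$. We recall the argument of \cite{FHS}, to show that the pure inputs do not affect it.

By the Carleman similarity principle, the zeros of $\partial_su$ and the preimages of the limits are discrete in the open strip. Choose $t_0\in(1/2,1)$ so that $\R\times\{t_0\}$ avoids them, and take $s_0$ large. The value $u(s_0,t_0)$ is attained at only finitely many other points $(s'_j,t_0)$ of this line. The map $U(s,t)=(u(s,t),t)$ embeds small disjoint closed discs $D_0$ and $D'_j$ around $(s_0,t_0)$ and these points. After shrinking $D_0$, any other point with the same image under $U$ as a point of $D_0$ lies in some $D'_j$.

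If the closed sets $D_0\cap U^{-1}(U(D'_j))$ do not cover $D_0$, their complement contains the required open set. Otherwise one of them has an interior point. Near it we have $u\circ\varphi=u$ for a local diffeomorphism $\varphi$ that preserves $t$. The map $\varphi$ is holomorphic, so it is a translation $s\mapsto s+\tau$, with $\tau\ne0$. By unique continuation $u$ is periodic in $s$. As it has limits, it is constant, which is a contradiction.

For triangles, we perturb $J$ over a relatively compact open subset of the domain that meets the side $\widetilde B_F$, and stays away from the ends and from the side $\widetilde A$. By unique continuation, a non-constant triangle has $du\ne0$ at points of this subset that are mapped close to $\Pi(\widetilde B_F)$. Since $J$ may depend freely on the point of the domain there, the Sard--Smale argument applies.
\end{proof}

\subsection{The ends of the moduli spaces}

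\begin{proof}[Proof of Propositions \ref{prop:strips} and \ref{prop:triangles}]
Regularity and the statements (1) follow from Lemmas \ref{lem:const} and \ref{lem:generic}. Consider a stable tree that is a limit of strips or of triangles with output at $\hat c$, and root it at the output. In the case of triangles, call the component that carries the structure $J$ the \emph{principal} component.

\emph{Step 1: every node has action in $(0,\ell(c)]$.} Sum \eqref{eq:area} over the subtree beyond a node. The action of the node is the area of this subtree plus the actions of the original inputs that lie on it. It therefore belongs to $[0,\ell(c)]$.

Suppose that it is zero. Then all components of the subtree are constant, and the only original input that it can carry is a diagonal one. The subtree does not contain the principal component, since it would then carry the input $x_{c'}$. A leaf of the subtree is thus a constant non-principal component with at most two special points. This contradicts stability.

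\emph{Step 2: the components.} By Step 1, no node is diagonal or without a jump. In particular, no component has its whole boundary on $B_F$, $\widetilde B_F$ or $\widetilde B_G$, since these have embedded projections. A component with its whole boundary on $A$ or $\widetilde A$ is holomorphic for the product structure. By Lemma \ref{lem:lift} it is a lift of a $J_P$-holomorphic polygon. That polygon is not constant, because a constant one has exactly one input and is unstable. So it belongs to some $\M(a;\bb')$.

For a limit of strips, the remaining components belong to spaces $\N_F$. For a limit of triangles, the principal component belongs to a space $\T$, and the remaining components are strips that have broken off at its three ends. By Lemma \ref{lem:lift} and our choice of $J$ on the ends, these are lifts along $W$ of elements of $\N_F$, strips corresponding to flow lines of $\delta$, and lifts along $V$ of elements of $\N_G$. All components are therefore regular.

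\emph{Step 3: dimensions.} By \eqref{eq:index}, joining moduli spaces of dimensions $k_1$ and $k_2$ at a corner component $C$ gives the expected dimension $k_1+k_2-\dim C+1$.

Consider a component that is a lift along a manifold $Z$, where $Z$ is $V$, $W$ or $V\times W$. It has one node leading towards the principal triangle or, for a limit of strips, towards the chain of strips. The corner component of this node is $\{\mathrm{point}\}\times Z$. All nodes not of this kind are transverse corners. The extra dimensions of the lifts thus cancel the terms $\dim C$.

Let $k_i\ge0$ be the dimension of the moduli space of the $i$th component, taken before lifting if that component is a lift. The original moduli space then has dimension
\[\sum_ik_i+(\text{number of nodes}).\]
If this is zero there are no nodes, so the moduli space is compact and hence finite. If it is one, a broken limit consists of two components, each of them rigid or the lift of a rigid polygon. Step 2 shows that it is one of the pairs listed in the propositions. The order of the words is the order of the pure inputs along $A$ or $\widetilde A$.

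Conversely, take one of the listed pairs. If one member has to be lifted, Lemma \ref{lem:lift} provides exactly one lift that matches the other member at the node, and shows that the evaluation maps are transverse. By Theorem \ref{thm:standard}(3), the pair is the limit of exactly one end.
\end{proof}

\appendix
\section{Two lemmas from Morse theory}

\begin{proof}[Proof of Lemma \ref{lem:model}]
We treat each component $E'\times\R^k$ separately. Embed $E'$ fibrewise in $M\times S^m$, where $m$ is large and $m+k$ is the same for all components. Identify a fibrewise tubular neighbourhood with the total space of a Euclidean vector bundle $\nu\to E'$. The function
\[F^\sharp=F+|v|^2\co\nu\times\R^k\to\R\]
generates the same Legendrian submanifold as $F$, with the same Maslov potential.

Let $\alpha$ be the form that agrees with $F$ at infinity. Given a ball $B\subset\R^k$ centred at the origin and a number $h>0$, there are a closed $k$-manifold $V'\supset B$ and an extension $\hat\alpha\co V'\to\R$ of $\alpha|_B$ with $|\hat\alpha|>h$ at all critical points outside $B$:
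\begin{itemize}
\item If $\alpha$ is linear, restrict it to a very large round sphere in $\R^k\times\R$, which contains $B$ as a graph.
\item If $\alpha=|\xi_+|^2-|\xi_-|^2$, extend each $|\xi_\pm|^2$ from a large ball to a sphere, with one further critical point of value $h_\pm$. Choose $h_->h$ and $h_+>h_-+h$, and take the difference of the two functions on the product of the spheres. Factors of dimension zero are omitted.
\end{itemize}

For large $B$, let $\hat F\co E'\times V'\to\R$ equal $F$ on $E'\times B$ and $\hat\alpha$ elsewhere. Let $\chi\co\R\to[-h,h]$ be smooth, equal to the identity on $[1-h,h-1]$, with $\chi'>0$ on $(-h,h)$, and equal to $\pm h$ outside that interval. The function $\chi(\hat F+|v|^2)$ extends by the constant $h$ to $M\times S^m\times V'$. For large $h$, and the same $h$ on all components, this gives a closed model. Choosing first $B$ and then $h$ large, we can make it agree with $F^\sharp$ on any given compact set. An exhaustion by compact sets defines the sequence $F_i$.

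For two families, $\delta^\sharp=F^\sharp-G^\sharp=\delta+|v|^2-|v'|^2$ is defined on a vector bundle $\nu\oplus\nu'$ over $E_F\times_ME_G$. Give the total space the metric determined by metric connections and the given metric on the base. The unstable manifold of $x_c$ is then the restriction of $\nu'$ to its unstable manifold for $\delta$. The stable manifold is the restriction of $\nu$ to its stable manifold for $\delta$. Hence the flow lines between the points $x_c$ are those of $\delta$, and they are transversely cut out.

Fix $a>0$ smaller than the length of every chord. The union of the unstable manifolds meets $\{\delta^\sharp\ge a\}$ in a relatively compact set. For large $i$ and $j$, a neighbourhood of the closure of this set lies in the domain of $F_i-G_j$, and $F_i-G_j=\delta^\sharp$ there. Any metric that agrees with ours near this closure gives the same flow lines between the points $x_c$.
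\end{proof}

The last lemma is due to Floer \cite{Flo}. We include a proof because $\delta$ has degenerate critical points, and because the almost complex structure has to be admissible.

\begin{lemma}\label{lem:floer}
In the setting of Section \ref{sec:triangles}, let $g$ be a metric on $Q=M\times V\times W$ that is Morse--Smale for the points $x_c$. There are admissible structures $J_t^\delta$ on $T^*Q$ for which the strips with boundary on $\widetilde B_G$ and $\widetilde B_F$, output $x_c$ and input $x_{c'}$ are regular, and correspond bijectively to the negative gradient flow lines of $\delta$ from $x_c$ to $x_{c'}$.
\end{lemma}

\begin{proof}
Dilations of the cotangent fibres preserve compatibility and admissibility. So it suffices to treat $\sigma F$ and $\sigma G$ for one small $\sigma>0$.

Use $g$ and its Levi-Civita connection to write $T(T^*Q)=TQ\oplus TQ$, and let $J_g(y,y')=(-y',y)$. Let $\tau_t^\sigma$ be the fibrewise translation by $\sigma\,d((1-t)G+tF)$. Choose compatible structures $J_t^\sigma$, smooth in $t$ and $\sigma\ge0$, that equal $(\tau^\sigma_t)_*J_g$ on $\{|p|\le1\}$ and $J_M\oplus J_V\oplus J_W$ outside a fixed compact set.

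For small $\sigma$, all strips under consideration lie in $\{|p|<1\}$. Otherwise, after translating, we find $\sigma_j\to0$ and strips $u_j$ with $|p|\ge1$ at some point $u_j(0,t_j)$. They lie in a fixed compact set, and their areas are at most $\sigma_j\lmax$. So no bubbling occurs, and a subsequence converges on compact sets to a constant map with boundary on the zero-section. This is a contradiction.

Write $(q,p)(s,t)=(\tau_t^\sigma)^{-1}u(s,t)$. The Cauchy--Riemann equation becomes
\[\partial_sq-\nabla_tp=\sigma\nabla\delta(q),\qquad \nabla_sp+\partial_tq=0,\qquad p|_{t=0,1}=0.\]
Let $H$ be the Hessian of $\sigma\delta$, and take $\sigma$ so small that $\|H\|\le1$. Since $\nabla_s\partial_tq=\nabla_t\partial_sq$, we obtain
\begin{equation}\label{eq:laplace}
\nabla_s^2p+\nabla_t^2p=H\nabla_sp.
\end{equation}
Put $\gamma(s)=\frac12\int_0^1|p|^2dt$. Integration by parts and the Poincar\'e inequality give
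\[\gamma''=\int_0^1\left(|\nabla_sp|^2+|\nabla_tp|^2+\langle p,H\nabla_sp\rangle\right)dt\ge\left(\pi^2-\tfrac14\right)\int_0^1|p|^2dt\ge0.\]
Since $\gamma\ge0$ tends to zero at both ends, it vanishes. Hence $p=0$, and $q$ is a gradient flow line of $\sigma\delta$ that does not depend on $t$. Conversely, each such flow line defines a strip.

At such a solution, an element $(y,y')$ of the kernel of the linearisation satisfies
\[\nabla_sy-\partial_ty'=Hy,\qquad \nabla_sy'+\partial_ty=0,\qquad y'|_{t=0,1}=0.\]
Then $y'$ solves \eqref{eq:laplace}, and so it vanishes by the same argument. The kernel is therefore that of the linearised gradient flow equation. By the Morse--Smale condition, its dimension is the difference of the Morse indices. This equals the index \eqref{eq:index}, so the strip is regular.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BC} F. Bourgeois and B. Chantraine, \emph{Bilinearized Legendrian contact homology and the augmentation category}, J. Symplectic Geom. 12 (2014), 553--583.

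\bibitem{Che} Yu. Chekanov, \emph{Differential algebra of Legendrian links}, Invent. Math. 150 (2002), 441--483.

\bibitem{DR} G. Dimitroglou Rizell, \emph{Lifting pseudo-holomorphic polygons to the symplectisation of $P\times\R$ and applications}, Quantum Topol. 7 (2016), 29--105.

\bibitem{EES0} T. Ekholm, J. Etnyre and M. Sullivan, \emph{Non-isotopic Legendrian submanifolds in $\R^{2n+1}$}, J. Differential Geom. 71 (2005), 85--128.

\bibitem{EES} T. Ekholm, J. Etnyre and M. Sullivan, \emph{Legendrian contact homology in $P\times\R$}, Trans. Amer. Math. Soc. 359 (2007), 3301--3335.

\bibitem{EGH} Y. Eliashberg, A. Givental and H. Hofer, \emph{Introduction to symplectic field theory}, Geom. Funct. Anal. (2000), Special Volume, Part II, 560--673.

\bibitem{Flo} A. Floer, \emph{Witten's complex and infinite-dimensional Morse theory}, J. Differential Geom. 30 (1989), 207--221.

\bibitem{FHS} A. Floer, H. Hofer and D. Salamon, \emph{Transversality in elliptic Morse theory for the symplectic action}, Duke Math. J. 80 (1995), 251--292.

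\bibitem{FR} D. Fuchs and D. Rutherford, \emph{Generating families and Legendrian contact homology in the standard contact space}, J. Topol. 4 (2011), 190--226.

\bibitem{Fuk} K. Fukaya, \emph{Unobstructed immersed Lagrangian correspondence and filtered $A_\infty$ functor}, arXiv:1706.02131.

\bibitem{FOOO} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, \emph{Lagrangian intersection Floer theory: anomaly and obstruction}, AMS/IP Stud. Adv. Math. 46, 2009.

\bibitem{GPS} S. Ganatra, J. Pardon and V. Shende, \emph{Microlocal Morse theory of wrapped Fukaya categories}, Ann. of Math. 199 (2024), 943--1042.

\bibitem{Gao} Y. Gao, \emph{Functors of wrapped Fukaya categories from Lagrangian correspondences}, arXiv:1712.00225.

\bibitem{HR} M. B. Henry and D. Rutherford, \emph{A combinatorial DGA for Legendrian knots from generating families}, Commun. Contemp. Math. 15 (2013); arXiv:1106.3357.

\bibitem{IS} S. Ivashkovich and V. Shevchishin, \emph{Reflection principle and $J$-complex curves with boundary on totally real immersions}, Commun. Contemp. Math. 4 (2002), 65--106.

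\bibitem{JT} J. Jordan and L. Traynor, \emph{Generating family invariants for Legendrian links of unknots}, Algebr. Geom. Topol. 6 (2006), 895--933.

\bibitem{LL} Y. Lekili and M. Lipyanskiy, \emph{Geometric composition in quilted Floer theory}, Adv. Math. 236 (2013), 1--23.

\bibitem{Liu} H. Liu, \emph{Partially wrapped contact Fukaya categories of 1-jet spaces}, arXiv:2611.01689.

\bibitem{NRSSZ} L. Ng, D. Rutherford, V. Shende, S. Sivek and E. Zaslow, \emph{Augmentations are sheaves}, Geom. Topol. 24 (2020), 2149--2286.

\bibitem{NT} L. Ng and L. Traynor, \emph{Legendrian solid-torus links}, J. Symplectic Geom. 2 (2004), 411--443.

\bibitem{RS} D. Rutherford and M. Sullivan, \emph{Generating families and augmentations for Legendrian surfaces}, Algebr. Geom. Topol. 18 (2018), 1675--1731.

\bibitem{Sch} F. Schm\"aschke, \emph{Floer homology of Lagrangians in clean intersection}, arXiv:1606.05327.

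\bibitem{She} V. Shende, \emph{Generating families and constructible sheaves}, arXiv:1504.01336.

\bibitem{Tra} L. Traynor, \emph{Generating function polynomials for Legendrian links}, Geom. Topol. 5 (2001), 719--760.

\end{thebibliography}

\end{document}
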